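\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathcal E}
\newcommand{\Rem}{\mathcal R}
\newcommand{\Bad}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Universal interior and boundary estimates\\ for stable solutions of fractional semilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Stable solutions of $(-\Delta)^su=f(u)$, $0<s<1$, are known to satisfy a
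universal interior H\"older estimate in the optimal range of dimensions
when $f$ is both nonnegative and convex. We show that convexity alone
suffices in this whole range. Nonnegativity alone suffices when
$n\le\max\{2,10s\}$, which is the optimal range if $s\ge9/10$, and it gives
a universal energy estimate in every dimension. For the Dirichlet problem
in a bounded $C^1$ domain, with $f$ nonnegative, nondecreasing and convex,
we prove universal pointwise estimates in a fixed neighborhood of the
boundary, with no restriction on the dimension. Hence the H\"older estimate
holds up to the boundary. In every smooth bounded domain, the extremal
solution for a convex nonlinearity has finite energy in all dimensions and
is bounded in the full range of the interior theory.
\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification.} 35B45, 35B65, 35R11, 35J61.

\noindent\textit{Keywords.} Fractional Laplacian, stable solutions, nonconvex
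nonlinearities, boundary regularity, extremal solutions.

\tableofcontents

\section{Introduction}

Let $0<s<1$, $L=(-\Delta)^s$ and $f\in C^1(\R)$. By a \emph{stable solution}
in an open set $D\subset\R^n$ we mean a function
$u\in L^\infty_{\rm loc}(D)$ such that
\[
 \|u\|_{L^1_s}=\int_{\R^n}\frac{|u(x)|}{1+|x|^{n+2s}}\dd x<\infty,
 \qquad Lu=f(u)\quad\text{in }\mathcal D'(D),
\]
and
\begin{equation}\label{stability}
 Q(\phi):=\int_{\R^n}|(-\Delta)^{s/2}\phi|^2-\int_Df'(u)\phi^2\ge0
 \qquad\text{for all }\phi\in C_c^\infty(D).
\end{equation}
An estimate is called universal if its constants do not depend on $f$.

For $s=1$, Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} obtained two
universal H\"older estimates in dimensions $n\le9$. The interior one needs
only $f\ge0$. The global one holds in all $C^3$ domains when $f$ is also
nondecreasing and convex, and Erneta \cite{Er} extended it to $C^{1,1}$
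domains. Huang, Zhou, and Zou \cite{HZZ} recently treated sign-changing $f$
in the interior, with a larger right-hand side.

In the fractional case, Cabr\'e and Sanz-Perela \cite{CS} proved the
interior estimate for $s=1/2$, $n\le4$, and nonnegative convex $f$. Xiao
\cite{X} reached all orders and the optimal range of dimensions, which had
been identified by Ros-Oton \cite{RO} for the exponential nonlinearity:
\begin{equation}\label{range}
 n=1,\qquad\text{or}\qquad n\ge2\ \text{ and }\
 \frac{\Gamma(n/2)\Gamma(1+s)}{\Gamma(n/2-s)}
 >\frac{\Gamma((n+2s)/4)^2}{\Gamma((n-2s)/4)^2}.
\end{equation}
This condition always holds for $n\le7$. It means $n\le8$ if $s=1/2$, and
$n\le9$ if $s\ge9/10$. When it fails, $-2s\log|x|$ is a singular stable
weak solution with an exponential nonlinearity.

\begin{theoremA}[{\cite[Theorem~1.1]{X}}]
Assume \eqref{range}, and let $f\in C^1(\R)$ be nonnegative and convex.
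Every stable solution in $B_2$ satisfies
\begin{equation}\label{holder}
 \|u\|_{C^\alpha(B_1)}+[u]_{H^s(B_1)}\le C\|u\|_{L^1_s},
\end{equation}
where $\alpha\in(0,1)$ and $C$ depend only on $n,s$.
\end{theoremA}

Compared with the local theory, Theorem~A has two limitations. It requires
convexity of $f$, and it leads to global bounds only in convex domains. We
first show that each of its two hypotheses on $f$ can be used without the
other.

\begin{theorem}[Interior H\"older estimate]\label{interior}
Let $f\in C^1(\R)$ and let $u$ be a stable solution in $B_2$. Then
\eqref{holder} holds, with $\alpha\in(0,1)$ and $C$ depending only on $n,s$,
in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $f$ is convex or concave, with no sign condition, and
\eqref{range} holds;
\item[\rm(ii)] $f(u)\ge0$ in $B_2$, with no convexity or monotonicity
condition, and $n\le\max\{2,10s\}$.
\end{enumerate}
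\end{theorem}

\begin{remark}\label{open}
For $s\ge9/10$, case (ii) covers the whole range \eqref{range} and is the
exact analogue of the interior theorem of \cite{CFRS}. For $s=1/2$ it gives
$n\le5$. One expects $f\ge0$ to suffice throughout \eqref{range}. We do not
prove this: for nonconvex $f\ge0$, the pairs in \eqref{range} with $n\ge3$
and $s<n/10$ remain open. Some hypothesis on $f$ is necessary, since
dilations of a layer solution \cite{CSi} are stable and uniformly bounded
but not equicontinuous.
\end{remark}

Case (ii) rests on a compactness estimate that is valid in all dimensions.

\begin{theorem}[Energy estimate]\label{energy}
Let $n\ge1$, $f\in C^1(\R)$, and let $u$ be a stable solution in $B_2$ with
$f(u)\ge0$ there. Then
$\|u\|_{H^t(B_1)}\le C_{n,s,t}\|u\|_{L^1_s}$ for every $t<3s/2$.
\end{theorem}

Earlier estimates of this type in all dimensions assume that $f$ is
nonnegative and convex. They are due to Cabr\'e and Sanz-Perela \cite{CS}
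for $s=1/2$, and to Peng and Zou \cite[Theorem~1.2]{PZ} for all $s$ when
$f$ is also nondecreasing, with a higher Sobolev order.

Our other main result concerns the Dirichlet problem
\begin{equation}\label{dirichlet}
 Lu=f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^n\setminus\Omega.
\end{equation}
It shows that singularities cannot approach the boundary, whatever the
dimension. We write $d(x)=\operatorname{dist}(x,\partial\Omega)$.

\begin{theorem}[Boundary estimate in all dimensions]\label{boundary}
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded $C^1$ domain, and let
$f\in C^1([0,\infty))$ be nonnegative, nondecreasing and convex. Let
$u\in H^s(\R^n)\cap L^\infty(\R^n)$ be a stable solution of
\eqref{dirichlet}, positive in $\Omega$. For every $\eps>0$ there is
$\delta=\delta(\Omega,s,\eps)>0$ such that
\begin{equation}\label{good}
 \left|\frac{d(x)\nabla u(x)}{u(x)}-s\,\frac{x-z}{|x-z|}\right|<\eps
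\end{equation}
whenever $x\in\Omega$, $z\in\partial\Omega$ and $|x-z|=d(x)\le\delta$.
Moreover, for every $\alpha\in(0,s)$ there are $\delta',C>0$, depending
only on $\Omega,s,\alpha$, such that
\begin{equation}\label{decay}
 u+d\,|\nabla u|\le C\|u\|_{L^1(\Omega)}\,d^\alpha
 \qquad\text{in }\Omega\cap\{d\le\delta'\}.
\end{equation}
\end{theorem}

In Section~\ref{s-global} we deduce a global $H^s$ estimate in every
dimension and a global H\"older estimate under \eqref{range}. For convex
$f$ and any smooth bounded domain, the extremal solution therefore has
finite energy in all dimensions and is bounded under \eqref{range}. These
are the fractional versions of the questions of Brezis and V\'azquez that
were answered for $s=1$ in \cite{CFRS}. In convex domains, the first
conclusion is due to Ros-Oton and Serra \cite{RS} and the second to Xiao
\cite{X}. In general domains, boundedness was known for $n<4s$, and for
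$n<10s$ if $ff''/(f')^2$ has a limit at infinity \cite{RS}.

The proof of Theorem~\ref{energy} starts from the nonlocal form of the
Sternberg--Zumbrun inequality \cite{SZ}, variants of which appear in
\cite{CSV,FS}. It controls changes in the direction of $\nabla u$. A
Liouville argument shows that this direction must change at each scale
where the source $f(u)$ has a record density. Summing over these scales
gives a gain of differentiability. This supplies the compactness that was
missing in \cite{CS}, where the radial test function of \cite{CFRS} was
already adapted to $2s<n<10s$. A second test function, with zero trace,
allows us to include $n=10s$. For Theorem~\ref{interior}(i), we show that
stability and convexity bound $f(u)$ from below, and then add a constant to
$f$ by altering $u$ far away. Theorem~A is used only in that argument.

For Theorem~\ref{boundary}, we insert in \eqref{stability} the difference
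between $u$ and its reflection across a plane close to $\partial\Omega$.
The computation is the antisymmetric one used for nonlocal moving planes
\cite{JW}, but it has to be localized, since the reflected cap need not
stay in $\Omega$. A rigidity theorem in the half-space shows that each
failure of \eqref{good} produces a definite reflection defect. Conversely,
the localization error is carried by the set where \eqref{good} fails. The
mass of $u^2$ near that set therefore decays faster than any power of $d$,
and so the set cannot approach the boundary. The rigidity theorem is a
fractional relative of the half-space theorems in \cite{CLZ,DSS}. Their
proofs use convexity of $u$ in the normal variable, which fails for $s<1$.

\section{Preliminaries}

From now on $n\ge2$. The one-dimensional cases of Theorems~\ref{interior}
and~\ref{energy} follow by adding a variable, which preserves the equation
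and stability \cite[Section~2.2]{X}. Unless stated otherwise, $C,c>0$
depend only on $n,s$ and on fixed exponents. We set $r_j=2^{-j}$ and
\[
 \|u\|=\|u\|_{L^1_s},\qquad \|u\|_{x,r}=\|u(x+r\,\cdot)\|,\qquad
 \omega_u(x,r)=\min_{c\in\R}\|u-c\|_{x,r}.
\]
Note that $\|u\|_{x,r}\le Cr^{-n}\|u\|$ if $|x|\le2$ and $r\le1$. If $u$ is
a stable solution and $a>0$, then so is $a(u(x+r\,\cdot)-c)$, for a
nonlinearity with the same sign, monotonicity and convexity. Thus it
suffices to prove interior estimates on some ball about the origin and then
to use a covering.

Let $k(z)=c_{n,s}|z|^{-n-2s}$ be the kernel of $L$, and write
\[
 \E(v,w)=\frac12\iint(v(x)-v(y))(w(x)-w(y))k(x-y),\qquad \E(w)=\E(w,w).
\]
If $\eta$ is a smooth cutoff and $w\in L^1_s$ is of class $H^s$ near its
support, then
\begin{equation}\label{cutoff}
 \E(\eta w)=\E(w,\eta^2w)+\Rem_\eta(w),\qquad
 \Rem_\eta(w)=\frac12\iint w(x)w(y)(\eta(x)-\eta(y))^2k(x-y).
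\end{equation}

We use the standard linear theory collected in \cite[Section~2.2]{X}. All
interior derivatives of an $s$-harmonic function are bounded by its $L^1_s$
norm. Locally bounded solutions of $Lu=f(u)$ belong to
$C^{1+\gamma}_{\rm loc}$ for some $\gamma>s$, with bounds depending only on
$\|u\|$, on local bounds for $u$, and on the $C^1$ norm of $f$ on the
corresponding range. By density, \eqref{stability} holds for $H^s$
functions with compact support in $D$.

If $v\in L^1_s$ and $Lv\ge0$ in $B_{2r}(x)$, testing with a cutoff gives
\begin{equation}\label{mass}
 r^{2s-n}\int_{B_{3r/2}(x)}Lv\le C\omega_v(x,r).
\end{equation}
If in addition $v\ge0$ in $\R^n$, averaging the Poisson inequality over the
radius gives the weak Harnack inequality
\begin{equation}\label{harnack}
 \|v\|_{x,r}\le C\essinf_{B_r(x)}v.
\end{equation}
We also use Kato's inequality: if $v\in L^1_s$ and
$Lv\le F\in L^1_{\rm loc}$ in an open set, then $Lv_+\le F_+$ there.

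Let $I(x)=b_{n,s}|x|^{2s-n}$ be the fundamental solution of $L$. Suppose
that $Lu=f(u)\ge0$ in $B_2$, and put $\mu=f(u)\mathbf1_{B_{3/2}}\dd x$. By
\eqref{mass},
\begin{equation}\label{split}
 u=I*\mu+h,\qquad \mu(\R^n)+\|h\|+\|h\|_{C^1(B_{5/4})}\le C\|u\|.
\end{equation}
For $x\in B_{1/2}$ and $j\ge0$, define the densities
$m_j(x)=r_j^{2s-n}\mu(B_{r_j}(x))$.

\begin{lemma}[Oscillation and densities]\label{osc}
For $x\in B_{1/2}$ and $j\ge0$,
\[
 \omega_u(x,r_j)\le C2^{-sj}\|u\|+C\sum_{i=0}^j2^{-s(j-i)}m_i(x).
\]
\end{lemma}
\begin{proof}
By \eqref{split}, $\|h-h(x)\|_{x,r}\le Cr^s\|u\|$ for $r\le1$. For
$|y|\le2$ we have $\|I(\cdot-y)\|\le C$, and for $|y|>2$ we have
\[
 \|I(\cdot-y)-I(y)\|\le C|y|^{s-n}.
\]
Indeed, $|I(z-y)-I(y)|\le C|z|^s|y|^{s-n}$ if $|z|<|y|/2$, and the
remaining $z$ contribute at most $C|y|^{-n}$. Rescale these bounds by $r_j$
and integrate them against $\mu$ over dyadic shells centered at $x$.
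\end{proof}

\section{The energy estimate}

In this section $u$ is a stable solution in $B_2$ with $f(u)\ge0$. Put
\[
 M=\|u\|_{H^s(B_{3/2})}+\|u\|,\qquad
 D_v(x,y)=|\nabla v(x)||\nabla v(y)|-\nabla v(x)\cdot\nabla v(y)\ge0.
\]

\begin{lemma}[Direction of the gradient]\label{direction}
We have $\iint_{B_1\times B_1}D_u(x,y)k(x-y)\le CM^2$.
\end{lemma}
\begin{proof}
Let $\bar u=\chi u$, where $\chi\in C_c^\infty(B_{3/2})$ equals one on
$B_{11/8}$. In $B_{5/4}$ we have $L\bar u=f(u)+g$ with
$\|g\|_{C^2(B_{5/4})}\le C\|u\|$. Hence $w_i=\partial_i\bar u\in H^s$
solves $Lw_i=f'(u)w_i+\partial_ig$ there. Take
$0\le\eta\in C_c^\infty(B_{5/4})$ equal to one on $B_1$. By \eqref{cutoff},
\[
 Q(\eta w_i)=\int\eta^2w_i\,\partial_ig+\Rem_\eta(w_i).
\]
After an integration by parts, the first term is at most $C\|u\|^2$. Since
$\partial_{x_i}\partial_{y_i}(\bar u(x)-\bar u(y))^2=-2w_i(x)w_i(y)$, two
integrations by parts give
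\[
 \Rem_\eta(w_i)=-\frac14\iint(\bar u(x)-\bar u(y))^2\,
 \partial_{x_i}\partial_{y_i}\bigl[(\eta(x)-\eta(y))^2k(x-y)\bigr]
 \le C\E(\bar u)\le CM^2.
\]
Here the boundary terms on $|x-y|=\eps$ are $O(\eps^{2-2s})$, because
$\bar u$ is Lipschitz. The lemma now follows from
\[
 0\le Q(\eta|\nabla u|)=\sum_iQ(\eta w_i)
 -\iint\eta(x)\eta(y)D_u(x,y)k(x-y).\qedhere
\]
\end{proof}

\begin{lemma}[A source of slow growth turns the gradient]\label{turn}
Given $0<\sigma<s$ and $C_0$, there is $\Lambda\ge2$ with the following
property. Let $v\in C^1(\overline B_\Lambda)\cap L^1_s$ satisfy
\[
 Lv\ge0\ \text{ in }B_\Lambda,\qquad \int_{B_1}Lv=1,\qquad
 \omega_v(0,R)\le C_0R^\sigma\quad(1\le R\le\Lambda).
\]
Then $\iint_{B_\Lambda\times B_\Lambda}D_v\ge1/\Lambda$.
\end{lemma}
\begin{proof}
Suppose that $v_l$ is a counterexample for $\Lambda=l$. After subtracting a
constant, summation over dyadic radii gives $\|v_l\|_{0,R}\le CR^\sigma$
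for $1\le R\le l$. By the decomposition \eqref{split} on each ball, the
sequence is precompact in $L^1_{\rm loc}$. Its tails are uniformly small
because $\sigma<2s$. A subsequence therefore converges in $L^1_s$ to a
function $v$ with the same growth, with $Lv\ge0$ in $\R^n$, and with
$Lv\ne0$.

Let $\rho\ge0$ be a mollifier. The expression $|a||b|-a\cdot b$ is convex
in each of $a,b$. By Jensen's inequality, $D_{v_l*\rho}\to0$ pointwise, so
$D_{v*\rho}\equiv0$. Thus $v*\rho=g(x\cdot e)$ for a unit vector $e$ and a
smooth nondecreasing $g$. We have $Lg\ge0$ on $\R$ and, by monotonicity,
$|g(t)|\le C(1+|t|)^\sigma$.

Fix $t_0\in\R$ and $\eps>0$. Since $\sigma<s$, the function
$g(t)+\eps(t_0-t)_+^s$ is nonconstant and attains its global minimum in
$(-\infty,t_0]$. It is $s$-superharmonic for $t<t_0$, so the minimum is at
$t_0$. Letting $\eps\to0$ gives $g(t)\ge g(t_0)$ for $t<t_0$. Hence $g$ is
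constant, which contradicts $Lv\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{energy}]
We may assume $\|u\|>0$ and $t=s+\sigma'/2$ with $0<\sigma'<\sigma<s$.

Step~1. Put $a_j(x)=2^{\sigma j}m_j(x)$ and
\[
 G_j=\bigl\{x\in B_{1/2}:a_j(x)\ge\max\{\|u\|,a_0(x),\dots,a_{j-1}(x)\}\bigr\}.
\]
For $x\in G_j$, Lemma~\ref{osc} gives
$\omega_u(x,Rr_j)\le C_0R^\sigma m_j(x)$ for $1\le R\le2^j$, with
$C_0=C_0(n,s,\sigma)$. Take $\Lambda$ from Lemma~\ref{turn}, and fix $j_0$
with $\Lambda r_{j_0}\le1/2$. Since $a_j\le C\|u\|$ for $j\le j_0$,
\begin{equation}\label{records}
 \sup_ja_j\le C\|u\|+\sup_{j>j_0}a_j\mathbf1_{G_j}\qquad\text{in }B_{1/2}.
\end{equation}
For $j>j_0$ and $x\in G_j$, apply Lemma~\ref{turn} to
$u(x+r_j\,\cdot)/m_j(x)$. This gives
\begin{equation}\label{record-cost}
 m_j(x)\,\mu(B_{r_j}(x))=r_j^{n-2s}m_j(x)^2
 \le Cr_j^2\iint_{B_{\Lambda r_j}(x)\times B_{\Lambda r_j}(x)}D_u\,k.
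\end{equation}

Step~2. The integral of $\mu(B_{r_j}(x))^{-1}\dd\mu(x)$ over a ball of
radius $r_j/2$ is at most one, so over a ball of radius $\Lambda r_j$ it is
at most $C$. Thus \eqref{record-cost}, Fubini's theorem and
Lemma~\ref{direction} give $\int_{G_j}m_j\dd\mu\le Cr_j^2M^2$. Summing over
$j>j_0$ and using \eqref{records}, we obtain
$\int_{B_{1/2}}\sup_ja_j\dd\mu\le CM^2$. With
$\mu'=\mathbf1_{B_{1/2}}\mu$, it follows that
\[
 \int|\xi|^{2t}|\widehat{I*\mu'}|^2\dd\xi
 =c\iint\frac{\dd\mu'(x)\dd\mu'(y)}{|x-y|^{n-2s+\sigma'}}
 \le C\sum_{j\ge0}2^{\sigma'j}\int m_j\dd\mu'\le CM^2.
\]
Since $\|I*\mu'\|\le C\|u\|$ and $u-I*\mu'$ is $s$-harmonic in $B_{1/2}$,
\begin{equation}\label{gain}
 \|u\|_{H^t(B_{1/4})}\le C\bigl(\|u\|_{H^s(B_{3/2})}+\|u\|\bigr).
\end{equation}

Step~3. Interpolation between $H^t$ and $L^1$ turns \eqref{gain} into
\begin{equation}\label{absorb}
 \|u\|_{H^s(B_{1/4})}\le\eps\|u\|_{H^s(B_{3/2})}+C_\eps\|u\|.
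\end{equation}
Let $\Phi$ be the supremum of $\rho^n\|u(x+\rho\,\cdot)\|_{H^s(B_1)}$ over
all balls with $B_{2\rho}(x)\subset B_{7/4}$. It is finite because
$u\in C^1(\overline B_{7/4})$. Given such a ball, put $r=\rho/3$ and cover
$B_\rho(x)$ by $C(n)$ balls $B_{r/8}(y)$ with $y\in B_\rho(x)$. Then
$B_{3r}(y)\subset B_{7/4}$. Applying \eqref{absorb} to each $u(y+r\,\cdot)$
and summing gives $\Phi\le C\eps\Phi+C_\eps\|u\|$. Hence
$\|u\|_{H^s(B_{3/4})}\le C\|u\|$. We conclude by applying \eqref{gain} to
$u(\cdot/2)$ and covering.
\end{proof}

\section{H\"older continuity without convexity}

\begin{lemma}[Densities over many scales]\label{scales}
Let $2\le n\le10s$, and let $u$ be a stable solution in $B_2$ with
$f(u)\ge0$. Then
\[
 \sum_{i=0}^Nm_i(0)\le C\sqrt N\,\omega_u(0,1)\qquad(N\ge1).
\]
\end{lemma}
\begin{proof}
We may assume $\|u\|=\omega_u(0,1)=1$ and, by \eqref{mass}, $N\ge5$. Let
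$U$ be the Caffarelli--Silvestre extension of $u$ \cite{CaSi}. We write
$X=(x,y)\in\R^{n+1}_+$, $R=|X|$, $\beta=(n-2s)/2$, and
$\mathrm d\nu=d_sy^{1-2s}\dd X$. The constant $d_s$ is chosen so that $\E(\phi)$ is
the least value of $\int|\nabla\Phi|^2\dd\nu$ among functions $\Phi$ with
trace $\phi$. By stability, the symmetric form
\[
 \widetilde Q(\Phi,\Psi)=\int\nabla\Phi\cdot\nabla\Psi\dd\nu
 -\int_{\{y=0\}}f'(u)\Phi\Psi
\]
is nonnegative on $H^1(\nu)$ functions supported in $\{R\le1\}$. For such
functions, $\int\nabla U\cdot\nabla\Phi\dd\nu=\int_{\{y=0\}}f(u)\Phi$.
Theorem~\ref{energy} and the Poisson formula give
$\int_{\{R<1\}}(U^2+|\nabla U|^2)\dd\nu\le C$.

Step~1. This step is the computation of \cite{CFRS,CS}. The dilation
$U(\lambda X)$ has boundary flux $\lambda^{2s}f(u(\lambda x))$. Its
difference quotients at $\lambda=1$ are locally bounded in $L^2(\nu)$ and
have locally bounded fluxes. By Caccioppoli's inequality,
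$Z=X\cdot\nabla U$ is locally in $H^1(\nu)$, and
$\widetilde Q(Z,\Phi)=2s\int\nabla U\cdot\nabla\Phi\dd\nu$.

Let $\eta=\eta(R)$ be Lipschitz and vanish for $R\ge1$, and take
$\Phi=\eta^2Z$. We have
$\nabla U\cdot\nabla Z=|\nabla U|^2+\frac12X\cdot\nabla|\nabla U|^2$ and
$\operatorname{div}(y^{1-2s}X)=(2\beta+2)y^{1-2s}$. Integration by parts
gives
\[
 \widetilde Q(\eta Z,\eta Z)=\int\Bigl[Z^2\Bigl(\eta'^2+\frac{4s\eta\eta'}R\Bigr)
 -2s|\nabla U|^2(\beta\eta^2+R\eta\eta')\Bigr]\dd\nu.
\]
The boundary term on $\{y=\eps\}$ tends to zero along a sequence, since $U$
has finite energy. Put $\rho=r_N$, and choose $\eta=\max\{R,\rho\}^{-\beta}$
for $R\le1/2$, with a fixed profile for $R\ge1/2$. On $\rho<R<1/2$ the
integrand is $\beta(\beta-4s)R^{-2\beta-2}Z^2$, which is nonpositive
because $n\le10s$. Hence
\begin{equation}\label{radial}
 \widetilde Q(\eta Z,\eta Z)
 +2s\beta\rho^{-2\beta}\int_{\{R<\rho\}}|\nabla U|^2\dd\nu\le C.
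\end{equation}
The same argument bounds the second term for every $\rho\le1/2$.

Step~2. Write $X=e^t\theta$, so that
$\mathrm d\nu=R^{2\beta+2}\dd t\dd\varsigma(\theta)$ for a finite measure
$\varsigma$ on the upper hemisphere. Put
$P(t)=\int U(e^t\theta)\,\theta_{n+1}\dd\varsigma$. By the energy bounds
above, $|P(-1)|\le C$ and $\int_{t-1}^t|P'|\le C$ for all $t\le0$.

Let $\chi(t)$ be a cutoff supported in $[\log\rho,-1]$, equal to one on
$[\log\rho+1,-2]$, and with $|\chi'|\le C$. The function
$\Psi=R^{-\beta}\chi(t)\theta_{n+1}$ has zero trace, and
$\widetilde Q(\Psi,\Psi)\le CN$. Since
$\int\nabla Z\cdot\nabla(\eta\Psi)\dd\nu=0$,
\[
 \widetilde Q(\eta Z,\Psi)
 =\int(Z\nabla\Psi-\Psi\nabla Z)\cdot\nabla\eta\dd\nu
 =\int(\beta^2\chi-2\beta\chi')P'\dd t=-\beta^2P(\log\rho)+O(1).
\]
The Cauchy--Schwarz inequality for $\widetilde Q$ and \eqref{radial} now
give $P(\log\rho)\le C\sqrt N$.

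Finally, the extension of $I$ is $b_{n,s}|X|^{2s-n}$, and the extension of
the function $h$ in \eqref{split} is bounded by $C$ on $\{R\le1\}$. For
$|X|=\rho$ we therefore have
\[
 U(X)\ge c\int(\rho+|z|)^{2s-n}\dd\mu(z)-C\ge c\sum_{i=0}^Nm_i(0)-C.
\]
Integrating against $\theta_{n+1}\dd\varsigma$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interior}(ii)]
It suffices to find $\alpha\in(0,s)$ such that
\begin{equation}\label{morrey}
 m_j(x)\le C2^{-\alpha j}\|u\|\qquad(x\in B_{1/2},\ j\ge0).
\end{equation}
Indeed, Lemma~\ref{osc} then gives $\omega_u(x,r)\le Cr^\alpha\|u\|$, and
Campanato's criterion gives the H\"older bound. The energy bound is
Theorem~\ref{energy}.

If $n=2$, then \eqref{record-cost}, Lemma~\ref{direction} and
Theorem~\ref{energy} give $m_j\le Cr_j^s\|u\|$ on $G_j$. By
\eqref{records}, we obtain \eqref{morrey} with any $\alpha=\sigma<s$.

Let $n\le10s$ and $x\in B_{1/2}$. For $j\ge1$, apply Lemma~\ref{scales} to
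$u(x+r_j\,\cdot)$ and then use Lemma~\ref{osc}:
\[
 \sum_{i=j}^{j+N}m_i(x)\le C\sqrt N\Bigl(2^{-sj}\|u\|
 +\sum_{i=0}^j2^{-s(j-i)}m_i(x)\Bigr).
\]
Take $N\ge2/s$ and $\alpha=1/N$. The sum $S=\sum_i2^{\alpha i}m_i(x)$ is
finite, since $f(u)$ is locally bounded. Multiplying by $2^{\alpha j}$ and
summing over $j\ge1$ gives
\[
 \tfrac12NS-C_N\|u\|\le C\sqrt N\,(\|u\|+S),
\]
with $C$ independent of $N$. For $N=N(n,s)$ large we obtain $S\le C\|u\|$,
and hence \eqref{morrey}.
\end{proof}

\section{Convex nonlinearities of either sign}

In this section $f\in C^1(\R)$ is convex and $u$ is a stable solution in
$B_2$. The concave case follows by considering $-u$.

\begin{lemma}[A lower bound for the source]\label{lower}
We have $f(u(0))\ge-C\bigl(\|u\|_{L^\infty(B_1)}+\|u\|\bigr)$.
\end{lemma}
\begin{proof}
Normalize $\|u\|_{L^\infty(B_1)}+\|u\|=1$, and suppose that $f(u(0))<-K$.
Choose $t\in(-2,u(0))$ with $f(t)\le-K$, and put $w=(u-t)_+$. Convexity
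gives $Lu\le f'(u)(u-t)-K$. We test this inequality with $\eta^2w$ and note
that $\E(u,\eta^2w)\ge\E(w,\eta^2w)$. By \eqref{cutoff} and stability,
\[
 K\int\eta^2w\le\Rem_\eta(w).
\]
Let $p_j=\int_{B_{r_j}}w$ and $\theta=(1-s)/n$. For $j\ge1$, take $\eta$
supported in $B_{r_j}$, equal to one on $B_{r_{j+1}}$, and with
$|\nabla\eta|\le C2^j$. For $x\in B_{r_j}$,
\[
 \int w(y)(\eta(x)-\eta(y))^2k(x-y)\dd y
 \le C\Bigl(4^jp_{j-1}^\theta+\sum_{i=0}^{j-2}2^{(n+2s)i}p_i+1\Bigr)=:J_j.
\]
The three terms come from $B_{r_{j-1}}$, from the remaining dyadic shells
in $B_1$, and from the exterior of $B_1$. For the first we used H\"older's
inequality, the bound $w\le3$ in $B_1$, and
$|z|^{2-n-2s}\in L^{1/(1-\theta)}_{\rm loc}$. Thus $Kp_{j+1}\le J_jp_j$.

Fix $b\ge2^{n+3}$ with $b^\theta\ge4$, and put $A=3b|B_1|$. The bound
$p_i\le Ab^{-i}$ holds for $i=0,1$. If it holds for all $i\le j$, then
$J_j\le C_1(n,s)$, so it holds for $i=j+1$ provided $K\ge C_1b$. For such
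$K$ we get $p_j=o(r_j^n)$. This is impossible, because $w$ is continuous at
the origin and $w(0)>0$.
\end{proof}

\begin{lemma}[Adding a constant to the source]\label{shift}
Assume \eqref{range}. If $K>0$ and $f(u)>-K$ on $\overline B_1$, then, with
$\alpha$ from Theorem~A,
\[
 \|u\|_{C^\alpha(B_{1/2})}+[u]_{H^s(B_{1/2})}\le C(\|u\|+K).
\]
\end{lemma}
\begin{proof}
The first Dirichlet eigenvalue $\lambda_1$ of $L-f'(u)$ in $B_1$ is
positive. Otherwise a first eigenfunction $\phi\ge0$ would minimize $Q$
among functions supported in $B_{3/2}$. This would give $L\phi=0$ in
$B_{3/2}\setminus\overline B_1$, where in fact $L\phi<0$.

For large $R$, let $h_R=-cKR^{2s}\mathbf1_{\{|x|>R\}}$, with $c=c(n,s)$
chosen so that $Lh_R(0)=K$. Then $\|h_R\|\le CK$, and $e_R=Lh_R-K$ tends to
zero uniformly on $\overline B_1$. Let $\mathbb G$ be the Green operator of
$B_1$, and consider the $C^1$ map
\[
 (\varphi,e)\longmapsto\varphi-\mathbb G\bigl[f(u+\varphi)-f(u)-e\bigr]
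\]
on $C(\overline B_1)\times C(\overline B_1)$. Its derivative in $\varphi$
at $(0,0)$ is a compact perturbation of the identity, and it is injective
because $\lambda_1>0$. The implicit function theorem gives functions
$\varphi_R$, vanishing outside $B_1$ and tending uniformly to zero, such
that $v_R=u+h_R+\varphi_R$ solves
\[
 Lv_R=f(v_R)+K\quad\text{in }B_1.
\]
For large $R$ this solution is stable in $B_1$, again because
$\lambda_1>0$. Moreover $f(v_R)+K>\eps$ in $B_1$ for a fixed $\eps>0$.

Choose a nonnegative, nondecreasing, convex $\chi\in C^1(\R)$ with
$\chi(t)=t$ for $t\ge\eps$. Then $v_R$ is a stable solution in $B_1$ for
the nonnegative convex nonlinearity $\chi\circ(f+K)$. Apply Theorem~A to
$v_R(\cdot/2)$ and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interior}(i)]
Put $M(r)=\|u\|_{L^\infty(B_r)}$. Let $3/2\le r<R\le7/4$, $\delta=(R-r)/4$
and $x\in B_r$. Lemma~\ref{lower}, used at scale $\delta$, gives
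\[
 f(u)\ge-C\delta^{-2s}\bigl(M(R)+\delta^{-n}\|u\|\bigr)
 \quad\text{on }\overline B_\delta(x).
\]
For $0<\eps<1$, we apply Lemma~\ref{shift} to $u(x+\eps\delta\,\cdot)$ and
obtain
\[
 M(r)\le C\eps^{2s}M(R)+C_\eps(R-r)^{-n}\|u\|.
\]
Choose $\eps$ with $C\eps^{2s}<2^{-n}$ and iterate along the radii
$7/4-2^{-j-2}$. Since $M(7/4)<\infty$, this gives $M(3/2)\le C\|u\|$.
Lemma~\ref{lower} now yields $f(u)\ge-C\|u\|$ in $B_{5/4}$, and
\eqref{holder} follows from Lemma~\ref{shift} by covering.
\end{proof}

\section{Monotone limits in a half-space}

In Sections~6 and~7, solutions are nonnegative in $\R^n$, and their
nonlinearities are nonnegative, nondecreasing and convex on $[0,\infty)$.
We extend the latter affinely to $\R$. For $x=(x',x_n)$ and $\lambda>0$, put
\[
 x^\lambda=(x',2\lambda-x_n),\qquad u^\lambda(x)=u(x^\lambda),\qquad
 w_\lambda[u]=(u-u^\lambda)_+\mathbf1_{\{x_n<\lambda\}}.
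\]

\begin{proposition}[Rigidity]\label{rigidity}
Let $u_l$ be a stable solution in $B_l\cap\{x_n>1/l\}$, with nonlinearity
$f_l$, which vanishes in $B_l\cap\{x_n<-1/l\}$. Assume that $\|u_l\|=1$ and
\[
 \int_{2/l}^l\int_{B_l}w_\lambda[u_l]\dd x\dd\lambda\longrightarrow0
 \qquad(l\to\infty).
\]
Then a subsequence converges in $C^1_{\rm loc}(\R^n_+)$ to $c\,x_n^s$, with
$c>0$.
\end{proposition}

We need two lemmas. The first is a form of the $\eps$-regularity theorems
of Figalli and Franceschini \cite{FF} and of Peng and Zou
\cite[Theorem~1.3]{PZ}. We include a short proof.

\begin{lemma}\label{epsreg}
There is $\eps=\eps(n,s)>0$ such that every stable solution in $B_2$ with
$\|u\|+f(1)\le\eps$ satisfies $u(0)\le1/2$.
\end{lemma}
\begin{proof}
Write $\omega_j=\omega_u(0,r_j)=\|u-c_j\|_{0,r_j}$ and $m_j=m_j(0)$. Then
$|c_0|+m_0\le C\eps$, $|c_{j+1}-c_j|\le C\omega_j$, and $c_j\to u(0)$. If
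$c_i\le1/2$, convexity gives $f(u)\le f(1)+2f'(u)(u-c_i)^2$. Stability and
Theorem~\ref{energy} then give $m_{i+1}\le C\eps r_i^{2s}+C\omega_i^2$.

Suppose that $\omega_i\le K\eps2^{-si}$ for $i\le j$, where $K\ge1$. Then
$c_i\le CK\eps\le1/2$ for $i\le j$ if $K\eps$ is small, and Lemma~\ref{osc}
yields $\omega_{j+1}\le C_2(\eps+K^2\eps^2)2^{-s(j+1)}$ with
$C_2=C_2(n,s)\ge1$. The induction closes for $K=2C_2$ and small $\eps$.
Thus $c_j\le1/2$ for all $j$.
\end{proof}

The second lemma is linear. It will exclude a finite limit as
$x_n\to\infty$, even a singular one.

\begin{lemma}[A maximum principle in slabs]\label{slab}
Let $\psi>0$ and $G\ge0$ be functions of $x'$ alone such that
\[
 \psi\in H^s_{\rm loc}(\R^n),\qquad \int_{B_R}\psi^2=O(R^n)\ \text{ as }R\to\infty,
 \qquad L\psi=G\psi\in L^1_{\rm loc}(\R^n).
\]
Suppose that $0\le v\le\psi$, that $v=0$ in $\{x_n<0\}$, and that $Lv\le Gv$
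in $\R^n_+$. Then $v+v^\lambda\le\psi$ for every $\lambda>0$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\psi$ and $\lambda$.

Step~1. We claim that $Lv\le Gv$ in all of $\R^n$. Let $\tilde v$ and $F$
be the convolutions of $v$ and $Gv$ with a mollifier in $x'$. Since
$v\le\psi(x')$, the function $\tilde v$ is locally bounded in $\R^n$. The
function $b=x_n^{s-1}\mathbf1_{\{x_n>0\}}$ is $s$-harmonic in $\R^n_+$, so
Kato's inequality gives $L(\tilde v-\eps b)_+\le F$ there. The same
inequality holds in a neighborhood of $\{x_n\le0\}$, where the nonnegative
function $(\tilde v-\eps b)_+$ vanishes. Let $\eps\to0$ and then remove the
mollification.

By Kato's inequality again, $w=(v+v^\lambda-\psi)_+$ satisfies $Lw\le Gw$
in $\R^n$. Moreover $0\le w\le\psi$, and $w$ vanishes outside the slab
$\{0\le x_n\le2\lambda\}$.

Step~2. For compactly supported $\phi\in H^s(\R^n)$ we have
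\begin{equation}\label{picone}
 \int G\phi^2\le\int|\xi'|^{2s}|\widehat\phi(\xi)|^2\dd\xi.
\end{equation}
To see this for smooth $\phi$, apply Picone's inequality
$\E(\psi_\eps,\phi^2/\psi_\eps)\le\E(\phi)$ on each horizontal slice and
use Fatou's lemma. Here and below the subscript $\eps$ denotes convolution
with an even mollifier. The general case follows by density. In particular,
$Gw^2\le G\psi^2\in L^1_{\rm loc}$.

For a cutoff $\eta$, \eqref{cutoff} and Step~1 give
\[
 \E(\eta w_\eps)\le\int Gw\,(\eta^2w_\eps)_\eps+\Rem_\eta(w_\eps).
\]
By \eqref{picone}, the right side is at most
$C_\eta(1+\|\eta w_\eps\|_{H^s})$. Hence $w\in H^s_{\rm loc}$, and we may
pass to the limit to get $\E(\eta w)-\int G\eta^2w^2\le\Rem_\eta(w)$. Since
$|\xi|^{2s}-|\xi'|^{2s}\ge s\xi_n^2(1+|\xi|^2)^{s-1}$, it follows from
\eqref{picone} that $s\|\partial_n(\eta w)\|_{H^{s-1}}^2\le\Rem_\eta(w)$.

A function $\phi$ supported in the slab satisfies
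$\phi=\chi(x_n)\bigl(\phi-\phi(\cdot-3\lambda e_n)\bigr)$ for a fixed
smooth cutoff $\chi$. Thus
$\|\phi\|_{H^{s-1}}\le C\|\partial_n\phi\|_{H^{s-1}}$, and we conclude that
\begin{equation}\label{gap}
 \|\eta w\|_{H^{s-1}}^2\le C\Rem_\eta(w).
\end{equation}

Step~3. For $R\ge1$, the kernel of $(R^{-2}-\Delta)^{s-1}$ is positive, and
it is at least $c|z|^{2-2s-n}$ for $|z|\le8R$. Its symbol is at most
$R^{2-2s}(1+|\xi|^2)^{s-1}$. In particular, the $H^{s-1}$ norm is monotone
on nonnegative functions. Put $\Phi(R)=\|w\mathbf1_{B_R}\|_{H^{s-1}}^2$.
Use \eqref{gap} with $\eta\ge0$ equal to one on $B_R$, supported in
$B_{2R}$, and with $|\nabla\eta|\le C/R$. This gives
\[
 \Phi(R)\le CR^{-2s}\Phi(4R)
 +C\int_{B_{2R}}w\int_{|y|>4R}\frac{w(y)}{|y|^{n+2s}}\dd y.
\]
By duality, $\int_{B_\rho}w\le C\rho^{n/2}\Phi(\rho)^{1/2}$ for $\rho\ge1$.
Consequently, a bound $\Phi(R)=O(R^p)$ with $p\le n$ improves to
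$\Phi(R)=O(R^{p-2s})$. We start from $p=n$ and reach a negative exponent in
finitely many steps. As $\Phi$ is nondecreasing, $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigidity}]
We pass to subsequences without relabeling.

Step~1. By Theorem~\ref{energy}, $u_l\to v$ in $H^s_{\rm loc}(\R^n_+)$ and
almost everywhere in $\R^n_+$. Extend $v$ by zero. For almost every
$\lambda>0$ we have $w_\lambda[u_l]\to0$ in $L^1_{\rm loc}(\R^n)$. Hence
$v\le v^\lambda$ in $\{x_n<\lambda\}$, so $v$ is nondecreasing in $x_n$.
The bound $u_l\le u_l^\lambda+w_\lambda[u_l]$ gives uniform integrability
near $\{x_n=0\}$. Thus $u_l\to v$ in $L^1_{\rm loc}(\R^n)$.

Let $\tau=1-\|v\|\ge0$. For $\phi\in C_c^\infty(\R^n_+)$, the function
$(1+|y|^{n+2s})L\phi(y)$ tends to $-c_{n,s}\int\phi$ at infinity. Therefore
$f_l(u_l)\to Lv-c_{n,s}\tau$ in $\mathcal D'(\R^n_+)$, and so
$Lv\ge c_{n,s}\tau$ there. On the other hand, \eqref{mass} and dominated
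convergence give
\begin{equation}\label{far}
 R^{-n}\int_{B_R(3Re_n)}Lv\le CR^{-2s}\|v\|_{0,R}\longrightarrow0
 \qquad(R\to\infty).
\end{equation}
Hence $\tau=0$. Thus $\|v\|=1$ and $u_l\to v$ in $L^1_s$.

Step~2. We identify the limit equation; compare the closedness theorems in
\cite{CFRS,PZ}. By Helly's theorem, $f_l$ converges pointwise to a
nondecreasing convex function $f:[0,\infty)\to[0,\infty]$. Let
$T=\sup\{t:f(t)<\infty\}$. Fatou's lemma and \eqref{mass} show that $v\le T$
almost everywhere, so $T>0$. If $T<\infty$, we redefine $f(T)$ as $f(T-)$.
For $t<T$, the convergence $f_l\to f$ is uniform on $[0,t]$. For
$\eta\in C_c^\infty(\R^n_+)$, convexity, the Cauchy--Schwarz inequality and
stability give
\[
 0\le\int\eta^2\bigl(f_l(u_l)-f_l(\min\{u_l,t\})\bigr)
 \le\int\eta^2f_l'(u_l)(u_l-t)_+
 \le\E(\eta)^{1/2}\,\E\bigl(\eta(u_l-t)_+\bigr)^{1/2}.
\]
The right side tends to zero when first $l\to\infty$ and then $t\uparrow T$.
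Hence $Lv=f(v)$ in $\R^n_+$. By \eqref{far}, $f(0)=0$. Thus $f(t)/t$ is
nondecreasing.

Step~3. The translates $v_h=v(\cdot+he_n)$ increase to a function
$\psi(x')$ as $h\to\infty$. Suppose that $\|v_h\|$ stays bounded. Then
$\psi\in L^1_s$, and $L\psi=f(\psi)$ in $\R^n$ by monotone convergence. By
\eqref{harnack}, $\psi>0$ and $\|\psi\|_{0,R}$ is bounded for $R\ge1$. The
rescaled estimates of Theorem~\ref{energy} pass from $u_l$ to $v$, and then
to $\psi$. Thus $\psi\in H^s_{\rm loc}$ and $\int_{B_R}\psi^2=O(R^n)$. With
$G=f(\psi)/\psi$ we have $Lv=f(v)\le Gv$ in $\R^n_+$, so Lemma~\ref{slab}
gives $v\le\psi-v^\lambda$. Letting $\lambda\to\infty$ gives $v=0$, a
contradiction.

Step~4. We have shown that $\|v_h\|\to\infty$. Fix $R$ and put
$t_h=\essinf_{B_R}v_h$ for $h>2R$. By \eqref{harnack}, $t_h\to\infty$, so
$T=\infty$. By \eqref{mass} and \eqref{harnack}, $f(t_h)\le CR^{-2s}t_h$.
Since $R$ is arbitrary and $f(t)/t$ is nondecreasing, $f\equiv0$.

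Thus $v\ge0$ is $s$-harmonic in $\R^n_+$ and vanishes outside. It is
locally bounded in $\R^n$, being monotone in $x_n$. By the boundary Harnack
principle \cite{Bog}, every such function is a multiple of $(x_n)_+^s$. The
multiple is positive because $\|v\|=1$.

Finally, let $x$ range over a compact subset of $\R^n_+$. For fixed small
$r$ and fixed large $A$, Lemma~\ref{epsreg} applies to $u_l(x+r\,\cdot)/A$
for all large $l$, since $f_l(A)\to0$. Hence the $u_l$ are locally
uniformly bounded in $\R^n_+$. By convexity,
$f_l\to0$ in $C^1_{\rm loc}([0,\infty))$. Linear regularity now gives
convergence in $C^1_{\rm loc}(\R^n_+)$.
\end{proof}

\section{Reflections and boundary regularity}

Let $\Omega,f,u$ be as in Theorem~\ref{boundary}, and fix $0<\eps\le s/4$.
Let $\Bad$ be the set of $x\in\Omega$ at which \eqref{good} fails for some
nearest boundary point $z$. For $j\in\mathbb Z$, put
\[
 \Bad_j=\Bad\cap\{r_j<d\le2r_j\},\qquad
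 \Bad_j^*=\bigcup_{x\in\Bad_j}B_{d(x)/4}(x),\qquad
 \Bad^*=\bigcup_j\Bad_j^*,\qquad b_j=\int_{\Bad_j^*}u^2.
\]

\begin{proposition}[Decay of the exceptional mass]\label{count}
There is an integer $J=J(n,s,\eps)\ge1$ with the following property. For
every $\kappa>0$ there is $j_0=j_0(\Omega,s,\eps,\kappa)\ge J$ such that
\[
 b_j\le\kappa\sum_{i\ge j-J}b_i\qquad(j\ge j_0).
\]
\end{proposition}
\begin{proof}
Let $R$ be large and $z_0\in\partial\Omega$. Take coordinates with origin
$z_0$ and inner normal $e_n$, and dilate so that $r_j$ becomes the unit of
length. We keep the names of all objects. If $j\ge j_0(\Omega,R)$, then
\begin{equation}\label{flat}
 \Omega\cap B_{R^2}=\{x_n>\gamma(x')\}\cap B_{R^2},\qquad
 |\gamma|+|\nabla\gamma|\le1/R.
\end{equation}
Note that the vector $(x-z)/|x-z|$ in \eqref{good} is the inner normal at
$z$. We abbreviate $w_\lambda=w_\lambda[u]$.

Step~1. There is $\Lambda=\Lambda(n,s,\eps)\ge2$ such that, if
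$R\ge10\Lambda$, $x\in\Bad_j\cap B_{R/2}$ and $\hat x=(x',0)$, then
\begin{equation}\label{defect}
 \|u\|_{\hat x,1}\le\Lambda\int_{2/\Lambda}^\Lambda
 \int_{B_\Lambda(\hat x)}w_\lambda\dd y\dd\lambda.
\end{equation}
Otherwise, take counterexamples with $\Lambda=l\to\infty$, allowing
$\Omega,f,u,R$ to vary subject to \eqref{flat}. Proposition~\ref{rigidity}
applies to the functions $u(\hat x+\cdot)/\|u\|_{\hat x,1}$. Along a
subsequence, $x-\hat x\to te_n$ and $d(x)\to t$ for some $t\in[1,2]$, while
the normals tend to $e_n$. The left side of \eqref{good} then tends to
zero, which contradicts $x\in\Bad$.

From now on $2/\Lambda\le\lambda\le\Lambda$, and $R$ is a sufficiently
large multiple of $\Lambda$.

Step~2. Write $w=w_\lambda$ and $k^*(x,y)=k(x-y^\lambda)$. We claim that
\begin{equation}\label{reflection}
 \iint_{B_R\times B_R}w(x)w(y)k^*(x,y)\le CR^{-2s}\int_{B_{4R}}w^2.
\end{equation}
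Let $\Sigma=\{x_n<\lambda\}$, $W=u-u^\lambda$ and
$\tilde w=W_-\mathbf1_\Sigma$. On $\Sigma\times\Sigma$, the kernels $k^*$
and $\bar k=k-k^*$ are symmetric and positive. Since $W\in H^s$ is odd
about $\partial\Sigma$, the inequality
\[
 2W(x)^2\le(W(x)-W(y))^2+(W(x)-W(y^\lambda))^2,
\]
integrated against $k^*$, shows that $W\mathbf1_\Sigma\in H^s$. Hence
$w,\tilde w\in H^s$.

Take $\eta\ge0$ equal to one on $B_R$, supported in $B_{2R}$, and with
$|\nabla\eta|\le C/R$. By \eqref{flat}, both $\eta w$ and its reflection
vanish outside $\Omega$. Functions in $H^s$ that vanish outside $\Omega$
are limits of functions in $C_c^\infty(\Omega)$, and $f(u),f'(u)$ are
bounded. So the equation, convexity and stability give
\[
 \E(W,\eta^2w)=\int\bigl(f(u)-f(u^\lambda)\bigr)\eta^2w
 \le\int f'(u)\eta^2w^2\le\E(w,\eta^2w)+\Rem_\eta(w).
\]
The function $W-w=-w^\lambda-\tilde w+\tilde w^\lambda$ vanishes where
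$w>0$. Therefore
\[
 \iint\eta(x)^2w(x)\bigl(w(y)k^*+\tilde w(y)\bar k\bigr)\le\Rem_\eta(w).
\]
Splitting $k=k^*+\bar k$ in $\Rem_\eta(w)$, we obtain
\begin{equation}\label{antisym}
 \begin{split}
 &\iint\eta(x)\eta(y)w(x)w(y)k^*+\iint\eta(x)^2w(x)\tilde w(y)\bar k\\
 &\qquad\le\frac12\iint w(x)w(y)(\eta(x)-\eta(y))^2\bar k\\
 &\qquad\le CR^{-2s}\int_{B_{4R}}w^2
 +\int\eta(x)^2w(x)\int_{|y|>4R}w(y)\bar k\dd y\dd x.
 \end{split}
\end{equation}

We absorb the last term. Put $t_x=\lambda-x_n$, so that
$|x-y^\lambda|^2-|x-y|^2=4t_xt_y$. For $x\in\Sigma\cap B_{2R}$ and
$y\in\Sigma\setminus B_{4R}$, the kernel $\bar k$ is therefore comparable
to $t_xt_y|y|^{-n-2s-2}$. If also $w(y)>0$, then $y\in\Omega$. In that case
$t_y\le2\Lambda$ for $|y|<R^2$, and $t_y\le2|y|$ otherwise, so
$t_y|y|^{-2}\le2\Lambda R^{-2}$. Hence
\[
 \int_{|y|>4R}w(y)\bar k\dd y\le C\Lambda\,t_xR^{-2-2s}\|u\|_{0,R}.
\]
On the ball $B_R(-6Re_n)$ we have $u=0$, so
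$\tilde w=u^\lambda\ge c\|u\|_{0,R}$ there by \eqref{harnack}. Hence
\[
 \int\tilde w(y)\bar k\dd y\ge c\,t_xR^{-1-2s}\|u\|_{0,R}.
\]
For $R\ge C\Lambda/c$, the second term on the left of \eqref{antisym}
dominates the last term on the right. This proves \eqref{reflection}.

Step~3. Let $E=\Bad^*\cap B_{5R}\cap\{d\le4\Lambda\}$. We claim that
\begin{equation}\label{carried}
 \int_{B_{4R}}w^2\le C\int_Eu^2.
\end{equation}
Let $x\in B_{4R}$ with $w(x)>0$. If $x\in\Bad^*$, then
$w(x)\le(u\mathbf1_E)(x)$. Suppose that $x\notin\Bad^*$. By \eqref{flat},
the vertical segment from $x$ to $x^\lambda$ lies in $\Omega$, and
\eqref{good} implies $\partial_nu>0$ at its points outside $\Bad$. Since
$u(x)>u(x^\lambda)$, the segment meets $\Bad$.

Let $y$ be the lowest point of the segment in the closure of $\Bad^*$, and
put $\rho=d(y)/5$. Then $u(x)\le u(y)$. As $\Bad^*$ is open,
$y\in\partial\Bad^*$ and $y\notin\Bad^*$. This has two consequences. First,
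$B_\rho(y)$ contains no point $p\in\Bad$, since otherwise $|p-y|<d(p)/4$.
Thus $|\nabla\log u|\le C/\rho$ in $B_\rho(y)$, and $u\ge cu(y)$ there.
Second, $\Bad^*$ contains balls of radius at least $d(y)/8$ arbitrarily
close to $y$, so $|B_\rho(y)\cap\Bad^*|\ge c\rho^n$.

By \eqref{flat}, $|x-y|\le2d(y)$ and $d(y)\le3\Lambda$. In particular,
$B_\rho(y)\cap\Bad^*\subset E$, and
\[
 w(x)\le u(y)\le C\rho^{-n}\int_{B_{11\rho}(x)}u\mathbf1_E.
\]
Thus $w$ is bounded almost everywhere in $B_{4R}$ by a multiple of the
Hardy--Littlewood maximal function of $u\mathbf1_E$. This proves
\eqref{carried}.

Step~4. Choose a maximal $1$-separated family $\{x_a\}$ in
$\Bad_j\cap B_{R/2}$. The sets $B_2(x_a)\cap\Omega\cap\{d>3/4\}$ cover
$\Bad_j^*\cap B_{R/4}$. By Theorem~\ref{energy} and \eqref{defect},
\[
 \int_{\Bad_j^*\cap B_{R/4}}u^2\le C\sum_a\|u\|_{\hat x_a,1}^2
 \le C_\Lambda\int_{2/\Lambda}^\Lambda\sum_a
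 \Bigl(\int_{B_\Lambda(\hat x_a)}w_\lambda\Bigr)^2\dd\lambda.
\]
The balls $B_\Lambda(\hat x_a)$ lie in $B_R$ and have overlap at most
$C_\Lambda$. Moreover $k^*\ge c_\Lambda$ on pairs of points in one of them.
Choose $J$ with $2^J\ge6\Lambda$, so that
$E\subset\bigcup_{i\ge j-J}\Bad_i^*$. Then \eqref{reflection} and
\eqref{carried} give
\[
 \int_{\Bad_j^*\cap B_{R/4}}u^2
 \le C_\Lambda R^{-2s}\sum_{i\ge j-J}\int_{\Bad_i^*\cap B_{5R}}u^2.
\]
Return to the original scale, and sum over a maximal $Rr_j/8$-separated
family of points $z_0\in\partial\Omega$. The smaller balls cover
$\Bad_j^*$, and the larger ones have overlap at most $C(n)$. Thus
$b_j\le C_\Lambda R^{-2s}\sum_{i\ge j-J}b_i$. Since $\Lambda$ does not
depend on $R$, we may choose $R$ with $C_\Lambda R^{-2s}\le\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{boundary}]
Normalize $\|u\|_{L^1(\Omega)}=1$. Constants may now depend on
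$\Omega,s,\eps$. Since $u$ is bounded and $|\Bad_i^*|\le C2^{-i}$, the
numbers $T_j=\sup_{i\ge j}2^ib_i$ are finite. Apply Proposition~\ref{count}
with $2^{J+1}\kappa=2^{-(n+4)J}$. It gives
\begin{equation}\label{Tj}
 T_j\le2^{-(n+4)J}\,T_{j-J}\qquad(j\ge j_0).
\end{equation}
In particular, $T_{j_0-J}$ is the maximum of $2^ib_i$ over
$j_0-J\le i<j_0$. These terms involve only points at a fixed distance from
$\partial\Omega$, so $T_{j_0-J}\le C$ by Theorem~\ref{energy}. Iterating
\eqref{Tj}, we find
\[
 b_j\le Cr_j^{n+5}\qquad(j\ge j_0).
\]
On the other hand, if $x\in\Bad_j$, then \eqref{harnack} gives
$u\ge c\|u\|_{x,d(x)/4}\ge cr_j^{2s}$ in $B_{d(x)/4}(x)$. Hence
$b_j\ge cr_j^{n+4s}$. The two bounds show that $\Bad_j$ is empty for
$j\ge j_1(\Omega,s,\eps)$, which proves \eqref{good}.

Given $\alpha<s$, take $\eps\le(s-\alpha)/4$. Decrease $\delta$ so that the
inner normals at boundary points within distance $2\delta$ differ by at
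most $\eps$. We may also assume that $z+te\in\Omega$ and $d(z+te)\ge t/2$
whenever $e$ is the inner normal at $z$ and $0<t\le\delta$. Then
\eqref{good} gives
\[
 \frac{\mathrm d}{\mathrm dt}\log u(z+te)\ge\frac{s-2\eps}{d(z+te)}\ge\frac\alpha t
 \qquad(0<t\le\delta).
\]
Moreover $|\nabla\log u|\le C$ on $B_{\delta/8}(z+\delta e/2)$, so
$u(z+\delta e/2)\le C\|u\|_{L^1(\Omega)}$. Thus $u\le Cd^\alpha$ where
$d\le\delta/2$. The gradient bound in \eqref{decay} follows from
\eqref{good}.
\end{proof}

\section{Global estimates and extremal solutions}\label{s-global}

\begin{corollary}[Global estimates in $C^1$ domains]\label{global}
Let $\Omega,f,u$ be as in Theorem~\ref{boundary}. In every dimension
$n\ge2$,
\[
 \|u\|_{H^s(\R^n)}\le C_{\Omega,s}\|u\|_{L^1(\Omega)}.
\]
If \eqref{range} holds, then also, for some $\alpha=\alpha(n,s)>0$,
\[
 \|u\|_{C^\alpha(\R^n)}\le C_{\Omega,s}\|u\|_{L^1(\Omega)}.
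\]
\end{corollary}
\begin{proof}
Normalize $\|u\|_{L^1(\Omega)}=1$. We have $\E(u)=\int_\Omega uf(u)$. Use
\eqref{decay} with exponent $s/2$. On a ball $B=B_{d(x)/4}(x)$ near the
boundary, \eqref{mass} and \eqref{harnack} give
$\int_Bf(u)\le Cd(x)^{n-2s}u(x)$. Hence $\int_Buf(u)\le C\int_Bd^{-s}$.
Since $d^{-s}$ is integrable in $\Omega$, a Whitney covering bounds the
contribution of a fixed boundary strip. For a fixed
$\eta\in C_c^\infty(\Omega)$, \eqref{cutoff} and Theorem~\ref{energy} give
$\int\eta^2uf(u)\le\E(\eta u)\le C$. Together with the Poincar\'e
inequality, this proves the first estimate.

Let $\alpha$ be the smaller of $s/2$ and the exponent in
Theorem~\ref{interior}(i). That theorem controls $u$ away from the
boundary. Near the boundary, use the gradient bound in \eqref{decay} if
$|x-y|\le d(x)/2$, and the bound for $u$ otherwise.
\end{proof}

Now let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain. Let
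$f\in C^1([0,\infty))$ be nondecreasing, with $f(0)>0$ and
$f(t)/t\to\infty$ as $t\to\infty$. By \cite[Proposition~1.2]{RS}, problem
\eqref{dirichlet} with nonlinearity $\lambda f$ has a minimal solution
$u_\lambda$ for $0<\lambda<\lambda^*$. These solutions are bounded and
stable, and as $\lambda\uparrow\lambda^*$ they increase to the extremal
solution $u^*\in L^1(\Omega)$.

\begin{corollary}[Extremal solutions]\label{extremal}
In this setting the following statements hold.
\begin{enumerate}
\item[\rm(a)] If $f$ is convex, then $u^*\in H^s(\R^n)$ and $u^*$ is
bounded near $\partial\Omega$, in every dimension.
\item[\rm(b)] If $f$ is convex and \eqref{range} holds, then
$u^*\in L^\infty(\Omega)$. This covers $n\le7$ for all $s$, and $n\le8$ for
$s=1/2$.
\item[\rm(c)] If $\Omega$ is convex and $n\le\max\{2,10s\}$, then
$u^*\in L^\infty(\Omega)$, whether or not $f$ is convex.
\end{enumerate}
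\end{corollary}
\begin{proof}
For (a) and (b), apply Theorem~\ref{boundary} and Corollary~\ref{global} to
$u_\lambda$. The constants do not depend on $\lambda$, and
$\|u_\lambda\|_{L^1}\le\|u^*\|_{L^1}$, so the bounds pass to $u^*$.

For (c), we use \cite[Proposition~1.8]{RS}: in a convex domain, every
positive bounded solution with a locally Lipschitz nonlinearity is at most
$C\|u\|_{L^1(\Omega)}$ in a boundary strip, where $C$ and the strip do not
depend on the nonlinearity. Theorem~\ref{interior}(ii) bounds $u_\lambda$
in the rest of $\Omega$, and we let $\lambda\uparrow\lambda^*$.
\end{proof}

\end{document}
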